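# An Approximation Scheme for Minimum-Weight Steiner Triangulation

Claude

*Autonomous unpublished manuscript*

**Abstract.** A *Steiner triangulation* of a planar point set $P$ is a triangulation of the convex hull of $P$ whose vertex set contains $P$. The Minimum-Weight Steiner Triangulation problem asks for one of smallest total edge length. It has been known since 1992 that the optimum can be approximated within a large constant factor. We prove the following.

- If T-junctions are allowed at a suitable cost, then some near-optimal solution has *low density*: every disk, down to any prescribed radius, meets only a bounded number of triangles larger than itself.
- For every fixed $\varepsilon>0$, a Steiner triangulation of weight at most $1+\varepsilon$ times the optimum can be computed in deterministic polynomial time.

## 1 Introduction

The *weight* of a triangulation is the total length of its edges. Finding a minimum-weight triangulation of a set $P$ of $n$ points in the plane is a classic problem, which Mulzer and Rote [12] proved NP-hard. Levcopoulos and Krznaric [11] gave a constant-factor approximation, and the factor was recently lowered to $4.575$ [16]. Remy and Steger [13] gave a quasi-polynomial approximation scheme.

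In mesh generation one may usually add vertices, called *Steiner points*. This changes the problem considerably: Eppstein [8] showed that the weight can drop by a factor $\Omega(n)$. Clarkson [4] gave an $O(\log n)$-approximation for the Steiner version. Eppstein [8] then used quadtrees to obtain constant factors for point sets and for convex polygons; the ratio usually quoted for point sets is $316$. Eppstein and Hadizadeh [9] recently showed that even convex polygons can require interior Steiner points, and they left the complexity of that case open. Shifted quadtrees have produced approximation schemes for many other network problems [2, 3]. To our knowledge, no approximation scheme for this problem was known, not even a quasi-polynomial one.

There are two obstacles. First, a long triangle cannot be cut cheaply, since every new vertex on it needs new long edges. Second, Steiner points cannot be rounded to a grid. A good triangulation may contain almost flat triangles, which an arbitrarily small perturbation turns over. The orientation constraints of these triangles may form long chains.

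**Our contribution.** We give a polynomial-time approximation scheme (Theorem 14). The input is any rational point set, so convex polygons are a special case. Steiner points may lie anywhere in the convex hull, including its boundary. Some authors also allow them outside the hull, and we do not treat that variant.

Our starting point is the method of Alkema and de Berg [1] for rectilinear Steiner trees in narrow strips. They use an exchange argument to limit the number of parallel edges. This yields *soft walls*, whose crossing patterns can be enumerated. They combine these with *hard walls*, whose two sides are independent.

We follow this plan at all scales at once. An exchange argument limits the number of long edges in any region (Section 3). Each side of a cell in a shifted quadtree [2] then becomes a soft wall for large triangles and a hard wall for small ones (Section 4). In [1] the Hanan grid supplies the possible Steiner points. Here no such grid is available, and we use the walls a second time to construct a substitute. They show that the orientation constraints have bounded treewidth. After a small sacrifice the constraints have bounded treedepth, and a single algebraic decomposition then provides polynomially many candidate points.

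## 2 Preliminaries

**Notation and terminology.** The points of $P$ have rational coordinates and are not all collinear. Let $H$ be their convex hull, $D$ its diameter, and $w$ its extent perpendicular to a fixed diametral segment. A *Steiner triangulation* is an edge-to-edge triangulation of $H$ into non-degenerate triangles whose vertices include $P$. Its weight is denoted $\|T\|$, and $\mathrm{OPT}$ is the infimum of all weights. Note that $2D\le\mathrm{OPT}\le 3nD$.

We write $|X|$ for the diameter of a set $X$. Logarithms are to base 2, and $\log^+x=\max(0,\log x)$. We assume that $1/\varepsilon$ is a sufficiently large integer. Constants in $O(\cdot)$ are absolute, while those in $O_\varepsilon(\cdot)$ may depend on $\varepsilon$. The *size* of a square $Q$ is its side length, and $3Q$ is the concentric square of three times that size.

**Known results.** The two *diamonds* of an edge are the open isosceles triangles that have the edge as base and base angles $\pi/8$.

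**Theorem 1** (Das and Joseph [6]). *In a minimum-weight triangulation of a finite point set, every edge has a diamond that contains no vertex.*

A graph has *treedepth* at most $d$ if its vertices can be arranged in a rooted forest with $d$ levels such that every edge joins an ancestor to a descendant.

**Theorem 2** (Dvořák and Sereni [7]). *For all $t$ and $\delta>0$ there is a computable $d$ with the following property. Every graph $G$ of treewidth at most $t$ has a random vertex set $Z$ such that each vertex lies in $Z$ with probability at most $\delta$, and $G-Z$ always has treedepth at most $d$.*

**Theorem 3** (Collins [5]). *Fix $m$. Given rational polynomials of bounded degree in $m$ variables, one can compute in polynomial time partitions of $\mathbb R^1,\dots,\mathbb R^m$ into cells, each with an algebraic sample point of bounded degree, such that:*

- *every polynomial has constant sign on every cell of $\mathbb R^m$;*
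- *dropping the last coordinate maps cells onto cells and sample points to sample points.*

The *entropy* of a partition of a segment $a$ into pieces of lengths $x_i$ is $\sum_i x_i\log(|a|/x_i)$. By Kraft's inequality, the entropy is at most $\sum_i x_i\,\mathrm{depth}(i)$ for every binary tree whose leaves are the pieces. Conversely, there is such a tree that respects the order of the pieces and has $\mathrm{depth}(i)\le\log(|a|/x_i)+2$ [10].

We also use some standard properties of graded quadtrees.

**Observation 4.** *Suppose the size of the leaf containing $z$ is $\Theta(\varphi(z))$, where $\varphi>0$ is 1-Lipschitz.*

1. *Every leaf touches $O(1)$ other leaves.*
2. *The leaves meeting a curve of length $\ell$ satisfy $\sum\min(\mathrm{size},\ell)=O(\ell)$.*
3. *A piece $X$ of a segment $a$ inside one leaf satisfies*
$$|X|\log(|a|/|X|)\le\int_X\log^+(|a|/\varphi)+O(\min(\mathrm{size},|a|)).$$

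*Proof.* A disk around $z$ of radius $\varphi(z)/2$ meets only $O(1)$ leaves, all of size $\Theta(\varphi(z))$. This gives the first two parts. The third follows from $x\log(m/x)\le m$ with $m=\min(\mathrm{size},|a|)$. ∎

**Very narrow point sets.** One case can be solved directly.

**Observation 5.** *If $w\le\varepsilon D/n$, then a $(1+O(\varepsilon))$-approximation can be computed in polynomial time.*

*Proof.* Make the diametral segment horizontal, and let $x_1\le\dots\le x_n$ be the abscissae of $P$. If a generic vertical line meets just one triangle, then one of its sides contains just one vertex. So generic vertical lines between $x_2$ and $x_{n-1}$ cross at least three edges, and $\mathrm{OPT}\ge 2D+x_{n-1}-x_2$.

Now draw vertical chords just to the left and right of each of $x_2,\dots,x_{n-1}$, and triangulate the slabs. The narrow slabs contribute $O(nw)$. The two end slabs are triangles, and each other slab needs one diagonal. The total is $2D+x_{n-1}-x_2+O(nw)$. ∎

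From now on we assume $w>\varepsilon D/n$.

**Tilings.** A *tiling* is a finite set of non-degenerate triangles, called *tiles*, that have disjoint interiors and union $H$. Tiles need not meet edge to edge, but a point of $P$ must be a corner of every tile containing it. A *contact* is a pair of sides $f,g$ of different tiles that overlap in a segment of length $x>0$. It costs $x$ if $f=g$, and otherwise it costs
$$x\bigl(7+\log(|f|/x)+\log(|g|/x)\bigr).$$
The *cost* of a tiling is the perimeter of $H$ plus the cost of all contacts. For a Steiner triangulation, cost equals weight.

**Lemma 6.** *A tiling can be turned into a Steiner triangulation whose weight exceeds its cost by an arbitrarily small amount, and which contains an arbitrarily small perturbation of every tile. If the corners are algebraic of bounded degree, then a rational triangulation with excess at most $\varepsilon D$ can be computed in polynomial time.*

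*Proof.* A *junction* is a corner $z=(1-t)a+tb$ in the relative interior of a side $ab$. This side is unique, and $z$ lies neither in $P$ nor on $\partial H$. Let $\nu_z$ be the unit normal of $ab$ pointing out of its tile. As in Tutte's method [15], we solve a linear system:
$$u(z)=(1-t)u(a)+t\,u(b)+\nu_z$$
for all junctions $z$, and $u=0$ at all other corners. One of $a,b$ is lexicographically larger than $z$. Hence the associated Markov chain is absorbing, and the system has a solution.

Move every corner $z$ by $\eta u(z)$ for a small $\eta>0$. Tiles keep their orientation, and each junction moves strictly off its side. Thus each run of contacts with $f\ne g$, between two consecutive corners common to both sides, opens into a thin monotone polygon. These polygons and the tiles are positively oriented, and their boundaries sum to $\partial H$. So they partition $H$.

In each thin polygon, draw a transversal segment from every junction towards the opposite side $f$. Stop it on a very flat convex arc spanned over $f$. The endpoints on this arc form a convex polygon with $f$, which we triangulate according to the order-respecting tree of [10]. What remains is one quadrilateral or triangle per contact.

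Up to vanishing terms, a contact of length $x$ accounts for $2x$ on its two sides and $x$ on a diagonal. In the two convex polygons it accounts for at most $x(\log(|f|/x)+\log(|g|/x)+4)$. This is its cost.

Every nonzero length and area in the tiling is at least $2^{-\mathrm{poly}}$, and so the linear system has an inverse of norm $2^{\mathrm{poly}}$. Hence polynomially many bits of precision suffice throughout. Points on $\partial H$ are rounded along $\partial H$. ∎

The next lemma is a form of Eppstein's quadtree lower bound [8]. For each power of two $\rho$, let $N_\rho$ be a maximal set of corners of a tiling with pairwise distances at least $\rho$. A pair $(v,\rho)$ with $v\in N_\rho$ is *active* if $\rho\le w$, or if a tile of diameter at least $\rho$ comes within $20\rho$ of $v$.

**Lemma 7.** *The sum of $\rho$ over all active pairs is at most a constant times the cost of the tiling.*

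*Proof.* The argument tolerates small perturbations, so by Lemma 6 we may consider a triangulation.

Suppose a triangle of diameter at least $\rho$ comes within $20\rho$ of $v$. The nearest such triangle has $v$ as a vertex or shares a vertex with a smaller triangle. So an edge $e$ with $|e|\ge\rho/2$ ends within $21\rho$ of $v$. Charging $\rho$ to $e$ gives each edge a total charge of $O(|e|)$.

For the other pairs we have $\rho\le w$. With the diametral segment horizontal, the length of the vertical chords of $H$ is a concave function with maximum at least $w/2$. The chords shorter than $\rho/2$ therefore occupy two intervals of total length at most $\rho D/w$. They contain $O(D/w)$ points of $N_\rho$, and these contribute $O(D)$ over all $\rho\le w$.

Around each remaining $v$, the part of $H$ within distance $2\rho$ has area $\Omega(\rho^2)$ and is covered by triangles $\Delta$ with $|\Delta|<\rho$. Charge $O(|\Delta|^2/\rho)$ to each of them. Each triangle receives $O(|\Delta|)$ in total. ∎

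## 3 Near-optimal tilings of low density

Fix a scale $\mu_0>0$. Let $T$ be a Steiner triangulation whose weight exceeds $\mathrm{OPT}$ by a sufficiently small multiple of $\min(\mu_0,\varepsilon D)$. We may assume that $T$ has minimum weight among the triangulations of its own vertex set.

For each edge, choose a side with an empty diamond and call it the *front*. For edges on $\partial H$ we choose the outside. The other side is the *back*.

**Parallel edges.** Let $B$ be a disk with center $o$ and radius $\rho$, and let $\alpha\le10^{-4}$. An *$\alpha$-bundle* at $B$ is a sequence of edges, ordered from top to bottom in some coordinate system with origin $o$, such that:

- consecutive edges are sides of a common triangle;
- each edge lies on a line $y=ax+b$ with $|a|\le\alpha$ and $|b|\le2\rho$;
- each edge has its left end at $x\le20\rho$ and its right end at $x\ge\rho/\alpha$.

**Lemma 8.** *The edges of length at least $40\rho/\alpha$ that meet $B$ are covered by $O(1/\alpha)$ such bundles.*

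*Proof.* Cut the circle of radius $X=10\rho/\alpha$ around $o$ into $O(1/\alpha)$ arcs of length at most $\rho$. Each of the edges crosses one of these arcs and continues for at least $X/2$ beyond it. Group the edges accordingly. For a given group, let the $x$-axis pass through the middle of its arc. All edges of the group satisfy $|y|\le1.1\rho$ for $0\le x\le X$.

Split the group just above the topmost edge whose front faces down. In either part, consider the region with $20\rho\le x\le X$ between the first and last edge. It lies in the front diamond of one of these two edges, so it contains no vertex. Hence every edge crossing its right side traverses the whole region. These edges form a bundle. ∎

**Lemma 9.** *Let $\rho\ge\mu_0/100$. A disk of radius $\rho$ contains $O(1)$ vertices that have an incident edge of length at least $\rho$. Consequently it meets $O(1)$ edges with length in $[\rho,4\rho]$.*

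*Proof.* Take $\alpha=10^{-4}$, cover the disk by $O(1)$ much smaller disks, and rename their radius $\rho$. By Lemma 8, it suffices to show that a bundle at such a disk $B$ has at most four different left ends in $B$.

Suppose not, and keep only the part of the bundle between the first and last edge that end in $B$. No edge in between extends to $x<-20\rho$, since both of its diamonds would then contain a vertex. So all left ends lie within $21\rho$ of $o$. List them as $x_0,\dots,x_m$, where $m\ge4$, merging consecutive repetitions.

Trim the sequence so that its first and last triangles have the sides $x_0x_1$ and $x_{m-1}x_m$. Let $w_1,\dots,w_k$ be the right ends. There are $k+m-2$ inner edges, each longer than $9000\rho$, and every $w_i$ is incident to one of them.

Place Steiner points $y,y'$ with abscissa $400\rho$ in the first and last triangle. Delete the inner edges, and add $yy'$, $yx_0$, $y'x_m$, $yw_1$ and $y'w_k$. Triangulate the left polygon arbitrarily. Together with $yy'$, $yx_0$ and $y'x_m$, this uses $m+3$ edges of length at most $430\rho$.

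Triangulate the right polygon by repeatedly cutting off the remaining $w_i$ farthest from $o$. This vertex is an ear. Indeed, it is a convex corner of the vertex-free polygon that it forms with its two neighbors and the points where their old edges cross $yy'$.

All vertices of the right polygon lie in a cone of angle $\pi/4$ at $o$. For two points in such a cone with $|ou|\le|ov|$, we have $|uv|\le|ov|-|ou|/5$. Here $|ou|/5\ge80\rho$, while an old edge at $w_i$ has length at least $|ow_i|-21\rho$. So each of the $k+1$ new long edges can be matched to a longer deleted edge, as follows.

- A diagonal $w_iw_j$ is matched to an edge at the vertex that it cut off.
- An edge from $y$ or $y'$ to $w_i$ is matched to an edge at $w_i$.
- Only the $w_i$ nearest to $o$ is joined to both $y$ and $y'$. Its second edge is matched to any unused deleted edge.

We save at least $9000(m-3)\rho-430(m+3)\rho>\rho$, which contradicts the choice of $T$. ∎

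A small disk can still meet many long triangles, all of different scales. This really happens, since a dense row of points is typically flanked by a pile of almost flat triangles. We now replace such piles by T-junctions.

**Stacks.** The *entry* of a triangle $\Delta$ is its longest side that has $\Delta$ at its back, if there is such a side. The triangle in front of the entry is the *parent* of $\Delta$. We call $\Delta$ *thin* if:

- $|\Delta|\ge\mu_0$;
- $\Delta$ lies in the $\varepsilon|\Delta|$-neighborhood of its entry; and
- both angles of $\Delta$ at the entry are at most $7\pi/8$.

Restrict the parent relation to thin triangles, and remove one link from each cycle. Process the resulting forest from the roots downwards, dividing it into *stacks*. A triangle $\Delta$ joins the stack of its parent if it lies in the $\varepsilon|\Delta|$-neighborhood of the entry of every ancestor in that stack. Otherwise it starts a new stack.

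A *tail* $F$ consists of a triangle at depth $t=1/\varepsilon$ in a stack, together with its descendants in that stack. Let $e$ be the entry of its first triangle. We *erase* the entries of all other triangles of $F$. The remaining sides, including $e$, are the *boundary edges* of $F$, and $\ell_F$ is their total length. We put $W_F=\sum_{\Delta\in F}|\Delta|$.

We retile $F$ using a quadtree in which a square $Q$ is split if $3Q$ meets a triangle of $F$ whose diameter is less than the size of $Q$. Observation 4 applies with
$$\varphi(z)=\min_{\Delta\in F}\bigl(|\Delta|+\mathrm{dist}(z,\Delta)\bigr).$$
The leaves cut $F$ into polygonal pieces. We triangulate each piece, using all leaf corners on its boundary as vertices. By Lemma 9 a leaf contains $O(1)$ vertices of $F$, so each piece has $O(1)$ corners. Let $\mathcal T$ be the tiling obtained by doing this for all tails.

**Lemma 10.** *The cost of $\mathcal T$ is at most $(1+O(\varepsilon))\|T\|$.*

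*Proof.* Consider one tail $F$. Make $e$ horizontal, at height $0$, with its triangle below it. All entries have slope at most $3\varepsilon$ in absolute value. By the angle condition, an upper side other than the entry is too steep to be an entry. So, by induction, every triangle of $F$ lies below its entry.

Let $I(\Delta)\subseteq e$ be the intersection of the vertical projections of the entries of $\Delta$ and its ancestors in $F$. It contains the projection of $\Delta$, except for at most $\varepsilon|\Delta|$ at each end. A vertical segment from an interior point of $I(\Delta)$ down to $\Delta$ meets only these entries.

The third vertex of $\Delta$ divides $I(\Delta)$ into at most two parts, and the interval of each child is one of these parts. This gives a binary tree whose leaves form a partition $\Pi$ of $e$. By Kraft's inequality,
$$\mathrm{entropy}(\Pi)\le\sum_{\Delta\in F}|I(\Delta)|\le|e|+(\text{erased length}).\tag{1}$$

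*Claim. Let $z\in A\in F$ and $\rho=\varphi(z)$. Then $z$ is within $O(\rho)$ of a vertex of $A$, or $z$ has height $O(\varepsilon\rho)$ in absolute value and lies on no boundary edge of $A$ other than $e$.*

Let $\Delta$ attain the minimum in $\varphi(z)$. Then $z$ is within $3\rho$ of $e$. Let $f$ be the entry of $A$. Since $f$ does not cross $e$, it is nowhere vertically above $e$.

Suppose first that $z$ lies horizontally beyond an endpoint $u$ of $f$. Then $u$ lies horizontally between $I(A)$ and $z$, so its height is at most $O(\varepsilon\rho)$. By the angle condition, $z$ is at least $|uz|/3$ lower than $u$. Hence $|uz|=O(\rho)$.

Otherwise $f$ passes over $z$ at height at most $O(\varepsilon\rho)$, and thus at distance $O(\rho)$. Suppose that $A$ has no vertex within $C\rho$ of $z$, for a large constant $C$. The front diamond of $f$ is empty, so $\Delta$ lies below $f$. Therefore $f$ meets the vertical segment from $I(\Delta)$ to $\Delta$, and $A$ is a proper ancestor of $\Delta$. The next entry $f'$ on this segment is another side of $A$. Both $f$ and $f'$ stay within $O(\varepsilon\rho)$ of height $0$ near $z$. The vertical line through $z$ meets both in their interiors, so $z$ lies between them and not on the third side. As $f'$ is erased, and $f$ is erased or equals $e$, the claim follows.

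We now bound the cost. The leaves meeting a boundary edge have total size $O(\ell_F)$, by Observation 4. A leaf of size $\rho$ lying inside $F$ contains a point whose height is at least $\rho/2$ in absolute value. This point lies in a triangle $A$ with $\varepsilon|A|\ge\rho/2$, and by the claim it is within $O(\rho)$ of a vertex of $A$. So these leaves have total size $O(\varepsilon W_F)$. The new tiles meet edge to edge inside $F$, so their mutual contacts cost $O(\ell_F+\varepsilon W_F)$.

A boundary edge $a$ may be subdivided from both sides. The entropy of a common refinement is at most the sum of the two entropies. Hence the contacts on $a$ cost at most $7|a|$ plus the entropies of the two subdivisions.

If $a\ne e$, the claim shows that $\varphi$ on $a$ is at least a constant times the distance to three fixed points. By Observation 4, the subdivision coming from $F$ then has entropy $O(|a|)$.

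On $e$, the function $\varphi$ is at least a constant times the distance to the endpoints of $\Pi$. This is because every $\Delta$ lies within $O(|\Delta|)$ of the endpoints of $I(\Delta)$. So the subdivision of $e$ has entropy at most $\mathrm{entropy}(\Pi)+O(|e|)$. By (1), the erased edges pay for the first term.

Thus each tail increases the cost by $O(\ell_F+\varepsilon W_F)$.

Finally, the two other sides of a thin triangle $\Delta$ together exceed its entry in length by at most $7\varepsilon|\Delta|$. This gives $\ell_F\le2|e|+7\varepsilon W_F$. In a stack whose diameters sum to $W$, let $E_i$ be the total length of the entries at depth $i$. The same inequality gives $E_t\le E_i+7\varepsilon W$ for all $i<t$. Averaging over $i$ yields $E_t\le8\varepsilon W$, and summing over all stacks proves the lemma. ∎

**Lemma 11.** *There is a $\kappa=O_\varepsilon(1)$, independent of $\mu_0$, such that every disk of radius $\rho\ge\mu_0$ meets at most $\kappa$ tiles of $\mathcal T$ of diameter at least $\rho$.*

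*Proof.* Let $\alpha$ be a small multiple of $\varepsilon$, and let $f_1,\dots,f_m$ be an $\alpha$-bundle at the disk.

If $f_j$ lies on the front side of $f_i$, then its endpoints avoid the front diamond of $f_i$. The two lines are within $4\rho+2\alpha|x|$ of each other at abscissa $x$. So at either end, $f_j$ stops at most $O(\alpha)|f_i|$ short of $f_i$. It follows that
$$f_i\text{ lies in the }O(\alpha)|f_i|\text{-neighborhood of }f_j.\tag{2}$$

In particular, two edges whose fronts face each other have the same length up to a factor 2. Suppose the first edge facing down comes before the last edge facing up. All edges between these two then have the same length up to a constant factor, and there are $O(1)$ of them by Lemma 9. Apart from these edges, the bundle consists of a prefix facing up and a suffix facing down. By symmetry we consider the prefix.

Let $\Delta_i$ be the triangle between $f_i$ and $f_{i+1}$. The angle between these sides is at most $2\alpha$. By (2), the third side is shorter than $f_i$, so $f_i$ is the entry of $\Delta_i$. The empty front diamond of $f_{i+1}$ gives the angle condition. By (2) again, $\Delta_i$ lies in the $\varepsilon|\Delta_i|$-neighborhood of every $f_j$ with $j\le i$.

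So each $\Delta_i$ is thin and is the parent of the next. Once one of them starts a stack, all later ones join that stack, except at the at most one link that was removed from a cycle. The prefix therefore meets $O(1)$ stacks and $O(1)$ tails, and all but $O(t)$ of its edges are erased.

Apply Lemma 8 to edges of length at least $40\rho/\alpha$, and Lemma 9 to shorter ones. Among the edges of length at least $\rho$ that meet a disk of radius $O(\rho)$, only $O_\varepsilon(1)$ are not erased, and the erased ones belong to $O_\varepsilon(1)$ tails.

A triangle of diameter at least $\rho$ that meets the disk either contains it or has a side of length at least $\rho/2$ nearby. This bounds the number of such triangles outside the tails, and the number of tails containing such a triangle.

A new tile of diameter at least $\rho$ lies in a leaf of size at least $\rho/2$, and all triangles of its tail that meet this leaf are at least that large. So $O_\varepsilon(1)$ tails contribute such tiles, each through $O(1)$ leaves. Each of these leaves is cut by $O_\varepsilon(1)$ boundary edges, by the same bounds at its own scale. ∎

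## 4 The approximation scheme

Choose $\delta\le\varepsilon$, with $1/\delta$ an integer, such that $\kappa^2\delta\log(1/\delta)\le\varepsilon$. Let $M$ consist of the $1/\delta$ largest powers of two below $\varepsilon D/n$. Let $\mathcal T$ be the tiling of Section 3 for $\mu_0=\min M$. By Lemma 7, some $\mu\in M$ satisfies
$$\mu\cdot\#N_\mu=O(\delta)\,\mathrm{OPT}.\tag{3}$$
Let $\sigma$ be the largest power of two below $\delta\mu^2/D$. Note that $D/\sigma=O_\varepsilon(n^2)$.

**Walls.** Let $S\in[2D,4D)$ be a power of two. Enclose $H$ in a root square of size $2S$, shifted by a uniformly random vector in $\sigma\mathbb Z^2\cap[0,S)^2$. Split it recursively into *cells*, down to *bottom cells* of size $\mu$. A line that contains a side of a cell is a *wall*. Its *level* is the largest size of such a cell.

We discard a tile $\Delta$ if $|\Delta|<\mu$, or if a wall of level at least $|\Delta|/\delta$ passes within $|\Delta|$ of it. The second event has probability $O(\delta)$. The *home* of a surviving tile is the cell containing it whose size lies in $[|\Delta|/\delta,2|\Delta|/\delta)$, or the root if there is no such cell.

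Join two surviving tiles if their distance is at most $\mu$. This *conflict graph* has treewidth $O_\varepsilon(1)$. To see this, give each cell $Q$ the bag of tiles within distance $\mu$ of $Q$ whose home is $Q$ or an ancestor of $Q$. The bags containing a tile form a subtree rooted at its home, and adjacent tiles share the bag of a bottom cell. By Lemma 11, each bag has $O_\varepsilon(1)$ elements.

We discard further tiles according to Theorem 2, and call the others *kept*. The conflict graph of the kept tiles has treedepth $d=O_\varepsilon(1)$. Every tile of diameter at least $\mu$ is kept with probability $1-O(\delta)$.

**Candidate points.**

**Lemma 12.** *From $P$, $\sigma$ and $d$ one can compute in polynomial time a set $\Sigma_0$ with the following property. The corners of the kept tiles can be moved into $\Sigma_0$, each by at most $2\sigma$, so that the tiles remain non-degenerate, interior-disjoint and inside $H$. All incidences among their corners, their sides, $P$ and $\partial H$ are preserved.*

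*Proof.* Take $6d$ variables describing a sequence of $d$ triangles. Apply Theorem 3 to the following polynomials:

- all orientation determinants and coordinate differences of the variable points and the points of $P$;
- all differences between a variable and a multiple of $\sigma$ within $\sigma$ of the corresponding coordinate range of $H$.

Let $\Sigma_0$ consist of all corners that occur in sample points.

Arrange the kept tiles in a forest with $d$ levels witnessing the treedepth. For a tile on level $i$, the path from its root to that tile defines a point of $\mathbb R^{6i}$. Replace the tile by the last triangle of the sample point of the cell containing this point.

Sample points project to sample points. So the replacements along any such path together form a single sample point, and all signs along the path are preserved. Adjacent tiles lie on a common path, and their relative position is determined by these signs. Non-adjacent tiles are more than $\mu$ apart and stay disjoint. ∎

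The moved tiles remain in their homes. The part of $H$ that they leave uncovered is the *gap*. It lies within $2\sigma$ of the discarded tiles. Indeed, the boundary of the union of the kept tiles consists of segments between corners, each lying on $\partial H$ or on a discarded tile. Moving these segments does not change their winding number around any interior point of $H$ that is farther than $2\sigma$ from the discarded tiles.

**Filling the gap.** Let $V$ be the set of corners of $\mathcal T$. Form a pruned quadtree by splitting a non-bottom cell $Q$ exactly when $3Q$ meets $V$. Observation 4 applies with $\varphi(z)=\mu+\mathrm{dist}(z,V)$. All input points and moved corners lie in bottom cells.

In each leaf, triangulate the gap by a fixed rule. As vertices, use only the corners of that part of the gap, together with the input points and tile corners that lie in it. We call this the *completion* of the leaf, and we declare the leaf to be the home of the new tiles.

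All corners now belong to a computable set $\Sigma$ of polynomial size. It consists of $\Sigma_0\cup P$, the cell corners, and the intersections of walls with lines spanned by $\Sigma_0\cup P$.

For a suitable $k=O_\varepsilon(1)$, Lemma 11 shows that the resulting tiling is *admissible* in the following sense.

- Every tile has its corners in $\Sigma$ and lies in its home.
- Every non-bottom cell is the home of at most $k$ tiles.
- Every cell meets at most $k$ tiles whose homes are its proper ancestors. These tiles form its *crossing pattern*.
- The tiles homed in a bottom cell form its completion, given its crossing pattern.

We next make the two sides of a wall independent. The *price* of an admissible tiling is the sum of three terms:

- the perimeter of $H$;
- the costs of all contacts between tiles with nested or equal homes;
- an amount $|f|(9+\log(s/|f|))$ for each side $f$ on the boundary of its own tile's home, where $s$ is the level of that wall.

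The price is at least the cost. Indeed, any omitted contact involves two such sides $f,g$ on one wall, with $|f|,|g|\le s$. If $g\subseteq f$, then $g$ pays for it. If neither contains the other, a contact of length $x$ costs at most $7x+|f|+|g|$, and each side has at most two contacts of this kind.

**Lemma 13.** *The expected price of the tiling just constructed is $(1+O(\varepsilon))\,\mathrm{OPT}$.*

*Proof.* Let $v\in N_\rho$ with $\rho\ge\mu$. Call $(v,\rho)$ *hit* if $\rho=\mu$, or if a discarded tile of diameter at least $\rho$ comes within $20\rho$ of $v$. Only active pairs can be hit. For $\rho>\mu$ this happens with probability $O(\kappa\delta)$.

Let $j(v,\rho)$ be the largest $i\ge0$ such that a wall of level $2^i\rho$ passes within $20\rho$ of $v$, or $0$ if there is none. Then $\Pr[j\ge i]=O(2^{-i})$. We show that the price exceeds the cost of $\mathcal T$ by at most
$$O(n\mu)+O(\kappa)\sum_{(v,\rho)\text{ hit}}\rho\,\bigl(1+j(v,\rho)\bigr).\tag{4}$$

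*Contacts between kept tiles.* There are $O(\kappa\,\#N_\mu)$ kept tiles and, by planarity, as many such contacts. The move changes the cost of each by $O(\sigma\log(D/\sigma))=O(\mu)$.

*Contacts within a completion, and sides on walls.* Consider a leaf of size $\rho$ that overlaps the gap. It lies within $7\rho$ of some $v\in N_\rho$. If $\rho>\mu$, then every tile of $\mathcal T$ within $2\sigma$ of the leaf has diameter at least $\rho$. So $(v,\rho)$ is hit, and each pair arises from $O(1)$ leaves.

The completion has $O(\kappa)$ tiles, plus $O(1)$ for each input point in the leaf. Its inner contacts and its sides on walls have total price $O(\kappa\rho(1+j))$, plus $O(\mu)$ for each input point.

*Contacts between a kept side $f$ and new tiles.* Let $U\subseteq f$ be the part bordering the gap. By Observation 4, these contacts cost at most $\int_U\log^+(|f|/\varphi)$, up to terms of the kinds already counted. Up to such terms, we may also evaluate the integral before the move.

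In $\mathcal T$, almost every $z\in U$ belongs to a contact, of some length $y(z)$, with a discarded tile. These old contacts cost at least $\int_U\log(|f|/y)$. The increase is therefore at most
$$\int_U\log^+(y/\varphi)\le\mathrm{length}(U)+\sum_{\rho\ge\mu}\mathrm{length}\{z\in U:\varphi(z)\le\rho\le y(z)\},$$
where $\rho$ ranges over the powers of two. The first term contributes $O(\kappa\rho)$ per leaf of size $\rho$ that overlaps the gap.

A point counted in the sum lies within $2\rho$ of some $v\in N_\rho$, and on a discarded tile of diameter at least $\rho$. So $(v,\rho)$ is hit. Moreover $|f|\ge\rho$, so only $O(\kappa)$ sides $f$ contribute near $v$, each with length $O(\rho)$. This proves (4).

We have $n\mu\le\varepsilon D$. By (3), the pairs with $\rho=\mu$ contribute $O(\kappa\delta)\,\mathrm{OPT}$ to (4) in expectation. For any other active pair,
$$\mathbb E\bigl[\mathbf 1_{\rm hit}(1+j)\bigr]\le\sum_{i\ge0}O\bigl(\min(\kappa\delta,2^{-i})\bigr)=O(\kappa\delta\log(1/\delta)).$$
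The result now follows from Lemmas 7 and 10 and the choice of $\delta$. ∎

**The algorithm.** Let $Q$ be a cell, and let $X$ be a set of at most $k$ interior-disjoint triangles that meet $Q$. We only consider triangles in $H$ that have their corners in $\Sigma$ and contain no input point except as a corner. Define

> $A[Q,X]$ := the least additional price of admissibly covering the rest of $Q\cap H$ by tiles homed in $Q$ or its descendants, when the crossing pattern of $Q$ is $X$.

For a bottom cell, this is the price of the completion. For any other cell, we enumerate the sets $Y$ of at most $k$ triangles in $Q$ that overlap neither each other nor $X$. Then
$$A[Q,X]=\min_Y\Bigl(p(Q,X,Y)+\sum_{Q'\text{ child of }Q}A[Q',(X\cup Y)_{Q'}]\Bigr).$$
Here $(X\cup Y)_{Q'}$ is the subset of triangles that meet $Q'$, and the entry is infinite if this subset has more than $k$ elements. The term $p(Q,X,Y)$ prices the contacts within $Y$, the contacts between $Y$ and $X$, and the sides of $Y$ on $\partial Q$.

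Every contact between tiles with nested homes is counted exactly once, at the smaller home. So the root entry with $X=\emptyset$, plus the perimeter of $H$, is the minimum price of an admissible tiling.

> **Algorithm** SteinerTriangulation$(P,\varepsilon)$
> 1. If $w\le\varepsilon D/n$, return the triangulation of Observation 5.
> 2. For each $\mu\in M$ and each shift, compute $\Sigma$ and fill the table $A$ from the bottom cells upwards.
> 3. Take the admissible tiling of least price found.
> 4. Convert it into a Steiner triangulation by Lemma 6, and return the result.

By Lemma 13, some choice in step 2 gives price $(1+O(\varepsilon))\,\mathrm{OPT}$. The output weighs at most this price plus $\varepsilon D$.

**The running time.** For fixed $\varepsilon$, the numbers of shifts, cells and candidate points are polynomial in $n$. Since $k$ is constant, the same holds for the number of table entries and the number of choices per entry. Each geometric test involves a bounded number of algebraic numbers of bounded degree. Each tiling has polynomially many contacts. So we can round every term of the price to a rational number while changing the total by at most $\varepsilon D$.

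Rescaling $\varepsilon$ by a constant gives our main result.

**Theorem 14.** *Let $\varepsilon>0$ be fixed. Given a set $P$ of rational points in the plane, not all collinear, one can compute in deterministic polynomial time a Steiner triangulation of $P$ with rational vertices and weight at most $(1+\varepsilon)\,\mathrm{OPT}$.*

## 5 Concluding remarks

We have shown that minimum-weight Steiner triangulations of point sets, and hence of convex polygons, can be approximated arbitrarily well in polynomial time. In particular, polynomially many Steiner points of polynomial bit length suffice for any fixed accuracy. The proof does not assume that the infimum is attained.

The exponent of the running time grows very quickly with $1/\varepsilon$, mainly because of Lemma 12. It would be interesting to know whether time $f(\varepsilon)\,n^{O(1)}$ is possible.

Two variants appear to need further ideas. If Steiner points may lie outside the hull, then convexity of the outer boundary becomes a long chain of constraints that our walls do not cut. In polygons with holes, the boundary can itself contain arbitrarily many long parallel edges, so Lemma 9 fails.
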